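# A Crystal of Dirac Strings, Cantor Spectrum at All Energies

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We use the $A_x=0$ gauge to study a charged particle in a square crystal of flux tubes. For a dense $G_\delta$ set of fluxes, the entire spectrum is a Cantor set of Hausdorff dimension zero and is purely singular continuous. For every non-integer rational flux, the bands touch only at a discrete set of energies.

---

Proofs of the Cantor spectrum predicted by Azbel and Hofstadter [1] have been of two kinds. The first replaces the plane by a lattice or a graph. The spectrum of Harper's operator has measure zero for every irrational flux [2] and Hausdorff dimension zero for generic flux [3], and there are related results for other lattices and graphs [4]. The second keeps the Schrödinger operator in the plane and reduces it to a perturbed Harper operator in an asymptotic regime. It gives Cantor structure in part of the spectrum, for special fluxes [5]. To our knowledge, no published result gives it for the whole spectrum of a periodic magnetic Schrödinger operator in the plane. The difficulty lies at high energy, where the bands overlap. At zero flux this overlap leaves only finitely many gaps, the Bethe–Sommerfeld property [6].

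We will treat all energies for a crystal of static anyons [7]. McCabe [8] quantized anyons in the gauge $A_x=0$, where the potential consists of Dirac strings, and recovered the 2-anyon spectrum, which is the problem of a single flux tube. He proposed the gauge for crystals of tubes and left them open. For such crystals one knows Hardy inequalities [9], zero modes of the Pauli operator [10], conditions for Landau levels to survive in an added uniform field [11], and a special solution at half flux [12].

Let $H_\alpha$ be the Hamiltonian ($\hbar=2m=1$) of a particle in the plane with a tube of flux $2\pi\alpha$ at each point of ${\bf Z}^2$, and with no other field or potential. Let $\Sigma_\alpha$ be its spectrum. We will prove the following.

**(I)** *There is a dense $G_\delta$ set of real $\alpha$ for which $\Sigma_\alpha$ has Hausdorff dimension zero and $H_\alpha$ has no eigenvalues. For these $\alpha$ the spectrum is an unbounded Cantor set of measure zero and is purely singular continuous. In particular, the Bethe–Sommerfeld property fails.*

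**(II)** *For every rational $\alpha\notin{\bf Z}$, the energies at which two magnetic Bloch bands touch form a set with no finite accumulation point. This remains true for complex quasimomenta and energies.*

The main work is (II), which we reduce by analytic continuation to an explicit problem at zero energy. The fourfold symmetry then forces the Fermi curves to be closed orbits, and closed orbits give very narrow bands at nearby fluxes. Since $H_{\alpha+1}=H_\alpha$ and complex conjugation reverses $\alpha$, we take $0<\alpha\le\frac12$.

We first construct the Hamiltonian. Attaching a horizontal string to each tube gives

$$A_x=0,\qquad A_y=2\pi\alpha\lfloor x\rfloor\sum_{n\in{\bf Z}}\delta(y-n).\tag{1}$$

The wavefunction $\psi$ is free inside each cell, and its phase jumps by $2\pi\alpha\lfloor x\rfloor$ across $y=n$. For $r=(x,y)$ in $Q=(0,1)^2$, collect the values $\psi(x+m,y+n)$ into a vector $\Psi(r)\in\ell^2({\bf Z}^2)$. The matching conditions become

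$$\Psi(1,y)=U\Psi(0,y),\qquad \Psi(x,1)=V\Psi(x,0),\tag{2}$$

where $(Ua)_{m,n}=a_{m+1,n}$ and $(Va)_{m,n}=e^{-2\pi i\alpha m}a_{m,n+1}$. Thus

$$VU=e^{2\pi i\alpha}UV.\tag{3}$$

For any unitaries on a Hilbert space $\mathcal K$ that obey (3), let $\mathcal D$ be the space of $\Psi\in H^1(Q;\mathcal K)$ satisfying (2). Let $H(U,V)$ be the operator of the closed form $\int_Q\|\nabla\Psi\|^2$ on $\mathcal D$. The pair above defines $H_\alpha$.

Functions vanishing near the corners are dense in $\mathcal D$, as one sees by truncating $\|\Psi\|$ and multiplying by a logarithmic cutoff. So $H_\alpha$ is the usual Friedrichs realization. A partition of unity then shows that a form core is spanned by

$$f(x,y)a+f(x-1,y)Ua\quad\text{and}\quad g(x,y)a+g(x,y-1)Va,\tag{4}$$

with $a\in\mathcal K$, $f\in C_c^\infty((-1,1)\times(0,1))$ and $g\in C_c^\infty((0,1)\times(-1,1))$.

Now let $\alpha=p/q$ in lowest terms. Then $U^q$ and $V^q$ commute with $U$ and $V$. Write them as $e^{iqK_1}$ and $e^{iqK_2}$, using a Borel logarithm. The pair $Ue^{-iK_1},Ve^{-iK_2}$ is a multiple of the $q\times q$ shift and clock matrices $U_0,V_0$. Hence every $H(U,V)$ decomposes, over the joint spectrum of $K$, into copies of

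$$H(k)=H(e^{ik_1}U_0,e^{ik_2}V_0),\qquad k\in\mathbb T={\bf R}^2/(2\pi/q){\bf Z}^2.\tag{5}$$

Each $H(k)$ has compact resolvent, and its ordered eigenvalues $E_j(k)$ are the bands. For the crystal, $K$ has Lebesgue spectrum filling $\mathbb T$, so $\Sigma_\alpha$ is the union of their ranges.

We call $F_E=\{k\in\mathbb T: E\in\operatorname{spec}H(k)\}$ the Fermi curve. The quarter turn $\Psi(x,y)\to\Psi(y,1-x)$ replaces $(U,V)$ by $(V^{-1},U)$. Thus $F_E$ is invariant under $(k_1,k_2)\to(-k_2,k_1)$.

We will now prove (II). The use of complex $k$ goes back to Thomas [13]; see [14] for a related treatment of band edges. Put $\Psi=e^{ik\cdot r}u$ and $\Pi=-i\nabla$. Then $H(k)=(\Pi+k)^2$ on the fixed form domain $\mathcal D$ of $U_0,V_0$, and this defines $H(k)$ for all $k\in{\bf C}^2$. For $s\in{\bf R}^2$ set

$$D_s=\Pi_x-i\Pi_y+s_1-is_2\quad\text{on }\mathcal D.$$

There is no field away from the tubes, so integration by parts on the core gives

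$$\|D_su\|=\|(\Pi+s)u\|,\qquad H(k)=D_t^*D_s.\tag{6}$$

Here the real vectors $s,t$ are fixed by $s_1-is_2=k_1-ik_2$ and $t_1+it_2=k_1+ik_2$. We write $L=|s-t|=2|\operatorname{Im}k|$.

Conjugation by $e_v=e^{2\pi iv\cdot r}$, $v\in{\bf Z}^2$, shifts $s$ by $2\pi v$. Bounds that are locally uniform in $s$ are therefore uniform. The operator $D_s$ has no kernel, since (3) forbids a common eigenvector of $U_0$ and $V_0$. By compactness, $\|D_su\|\ge c\|u\|$ for all $s$. Here and in the rest of the proof of (II), positive constants $c,C$ may depend on $\alpha$ but not on $s,t$.

Let $P_s$ be the orthogonal projection on $\mathcal Z_s=\ker D_s^*$. There are then uniformly bounded operators $R_s$ with

$$R_sD_s=1,\qquad D_sR_s=1-P_s.\tag{7}$$

By (6), $D_s$ maps $\ker H(k)$ onto the space of $f\in\mathcal Z_t$ with $P_sf=0$. We therefore need the overlap of $\mathcal Z_s$ and $\mathcal Z_t$.

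To find it, we pass to the Coulomb gauge, where the zero modes have the Aharonov–Casher form [10,15]. Let $z=x+iy$ and let $\sigma$ be the Weierstrass sigma function of the square lattice. The function

$$G=\pi|z|^2-\log|\sigma(z)|^2+\text{const}$$

is periodic, with $-\Delta G=4\pi\big(\sum_{v}\delta^2(r-v)-1\big)$. We choose the constant so that its Fourier coefficients are

$$G_v=\frac1{\pi\max(1,|v|^2)}.\tag{8}$$

The Coulomb potential is $\alpha(-\partial_y,\partial_x)\log|\sigma|$. It is the sum of the periodic potential $-\frac\alpha2(-\partial_y,\partial_x)G$ and the potential of the uniform field $B=2\pi\alpha$.

An element of $L^2(Q;{\bf C}^q)$ is a wavefunction on a row of $q$ cells, that is, a section of a flat line bundle over the torus ${\bf R}^2/(q{\bf Z}\times{\bf Z})$ with $q$ punctures. The field $B$ has flux $2\pi p$ through this torus. With the magnetic periodicity conditions of $B$, the Coulomb potential defines a flat bundle with the same holonomy around each puncture. We choose the two phases in these conditions so that the holonomies around the torus also agree. The two descriptions are then gauge equivalent.

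Let $\Pi^0$ be the kinetic momentum in the uniform field, and put $w=e^{\alpha G}$. Away from the tubes,

$$D_s^*=w^{1/2}(\Pi^0_x+i\Pi^0_y+s_1+is_2)w^{-1/2}.$$

Near a tube, $w$ is $|r|^{-2\alpha}$ times a smooth positive function. If $w^{1/2}g$ is a square integrable zero mode, then $g$ is square integrable, so its singularities are removable. Conversely, every smooth zero mode $g$ of the middle factor gives an element of $\mathcal Z_s$, because $w$ is integrable and the core (4) avoids the tubes.

The Hilbert space of the uniform field is $L^2({\bf R})\otimes{\bf C}^p$, with $\Pi^0$ acting as a harmonic oscillator on the first factor. Hence

$$\mathcal Z_s=\{w^{1/2}(\Omega_s\otimes a):a\in{\bf C}^p\},\qquad|\langle\Omega_s,\Omega_t\rangle|=e^{-|s-t|^2/4B},\tag{9}$$

where $\Omega_s$ is a normalized coherent state. For $f=w^{1/2}(\Omega_s\otimes a)$, the norms $\|f\|$ and $\|a\|$ are uniformly equivalent. At distance $\varrho$ from the nearest tube,

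$$|f|\le C\varrho^{-\alpha}\|f\|,\qquad|(\Pi+s)f|\le C\varrho^{-\alpha-1}\|f\|.\tag{10}$$

Multiplication by $e_v$ shifts $\Pi^0$ by $2\pi v$. It is therefore an oscillator displacement tensored with a unitary $p\times p$ matrix $W_v$, and $W_vW_{v'}$ equals $W_{v+v'}$ up to a phase. The two basic displacements commute up to $e^{\pm i(2\pi)^2/B}=e^{\pm2\pi iq/p}$, a primitive $p$-th root of unity. Since the $e_v$ commute, $W_{(1,0)}$ and $W_{(0,1)}$ are clock and shift matrices, up to phases. In particular $W_{pv}$ is a scalar, and the $W_v$ with $0\le v_i<p$ form an orthogonal basis of the $p\times p$ matrices.

Expand $w=\sum w_ve_v$. By (9), the overlap matrix of $\mathcal Z_s$ and $\mathcal Z_t$ is

$$T=\sum_v\lambda_vW_v,\qquad|\lambda_v|=|w_v|e^{-\beta|v-b|^2},\qquad\beta=\frac{\pi}{2\alpha}\ge\pi,\quad b=\frac{t-s}{2\pi}.\tag{11}$$

We need two properties of the $w_v$. The series for $e^{\alpha G}$ converges in $L^1$. So $w_v=\delta_{v0}+w'_v$, where $w'$ is the convolution of (8) with a non-negative sequence and $w'_v\ge\alpha G_v>0$. The singularity $|r|^{-2\alpha}$ makes $w_v$ asymptotic to a positive multiple of $|v|^{2\alpha-2}$. This gives the first property,

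$$w_v\ge c(1+|v|)^{2\alpha-2}.\tag{12}$$

For the second, let $\xi=e^{-\beta}$, $\rho(0)=1$, and $\rho(m)=\xi^{(|m|-1)^2+1}$ for $m\ne0$. We claim that for every $\kappa\in{\bf Z}^2$,

$$\sum_{d\ne0}\rho(d_1)\rho(d_2)\,w_{\kappa+d}\le0.92\,w_\kappa.\tag{13}$$

From (8), $G_{v+d}\le(1+|d_1|)^2(1+|d_2|)^2G_v$. At most two nearest neighbours of $v$ are closer to the origin than $v$, so also $\sum_{|d|=1}G_{v+d}\le(4+4+1+1)G_v$. Both inequalities pass to $w'$ by convolution. Put

$$S=\sum_{m\in{\bf Z}}(1+|m|)^2\rho(m)=1+8\xi+18\xi^2+32\xi^5+\cdots.$$

Use the second inequality for $|d|=1$ and the first for all other $d$. The contribution of $w'$ to (13) is then at most $[10\xi+(S^2-1-16\xi)]w_\kappa$.

The term $\delta_{v0}$ contributes only when $\kappa\ne0$. Its ratio to $w_\kappa$ is at most $2\beta|\kappa|^2\rho(\kappa_1)\rho(\kappa_2)\le2\beta\xi$. The total, $S^2-1-6\xi+2\beta\xi$, decreases for $\beta\ge\pi$. At $\beta=\pi$ we have $S<1.38$, $6\xi>0.259$ and $2\beta\xi<0.272$. This proves (13).

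The key step is to show that $T$ can be small in at most one direction. More precisely, *every two-dimensional subspace of $\mathcal Z_t$ contains an $f\neq0$ with*

$$\|P_sf\|\ge c(1+L)^{2\alpha-2}\|f\|.\tag{14}$$

Suppose that $\|Ta\|\le\varepsilon\|a\|$ on a two-dimensional subspace of ${\bf C}^p$. The $p\times p$ matrices $X$ with range in this subspace form a space of dimension $2p$. Put $\tau(n)=\operatorname{tr}(W_nX)$ for $n\in{\bf Z}^2$. The modulus of $\tau$ has period $p$ in each variable, so only $2p-1$ linear conditions are needed to make $\tau$ vanish on both coordinate axes. Choose such an $X$ with Hilbert–Schmidt norm 1.

Take a closed unit lattice square containing $b$, and define

$$\ell(n)=\max_\kappa\,2\beta\,n\cdot(\kappa-b)\ge0,\qquad\mu=\sup_n|\tau(n)|e^{-\ell(n)},$$

where $\kappa$ runs over the four corners of the square. The number $\mu$ is finite. The sum of $|\tau|^2$ over $0\le n_i<p$ is $p$, so $\mu\ge p^{-1/2}e^{-4\beta p}$.

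Let $n$ lie off the axes, and let $\kappa$ be the corner that attains $\ell(n)$. Since $|\operatorname{tr}(W_{n-\kappa}TX)|\le\sqrt p\,\varepsilon$, equation (11) gives

$$|\tau(n)|\le\frac{\sqrt p\,\varepsilon}{|\lambda_\kappa|}+\sum_{d\ne0}\frac{w_{\kappa+d}}{w_\kappa}\,e^{-\beta|d|^2-2\beta d\cdot(\kappa-b)}\,|\tau(n+d)|.\tag{15}$$

The function $\ell$ is linear in each closed quadrant, and its slope jumps by $2\beta$ across an axis. Because $n_i\ne0$, a step $d_i$ overshoots the axis by at most $|d_i|-1$. Thus

$$\ell(n+d)-\ell(n)\le2\beta\,d\cdot(\kappa-b)+2\beta\sum_{i=1,2}\max(|d_i|-1,0).$$

Multiply (15) by $e^{-\ell(n)}$ and use $|\tau(n+d)|\le\mu e^{\ell(n+d)}$. The exponential factors in the sum are then bounded by $\rho(d_1)\rho(d_2)$. Since $\tau$ vanishes on the axes, (13) yields

$$\mu\le0.92\,\mu+\frac{\sqrt p\,\varepsilon}{\min_\kappa|\lambda_\kappa|}.$$

At each corner $|\lambda_\kappa|\ge e^{-2\beta}w_\kappa$. By (12), $\varepsilon\ge c(1+L)^{2\alpha-2}$, which proves (14).

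When $b\in{\bf Z}^2$, more is true. Since $\xi^{m^2}\le\rho(m)$, (13) shows that the term $v=b$ dominates the sum (11). In that case (14) holds for every $f\in\mathcal Z_t$.

We next allow $E\ne0$, with $E$ in a fixed bounded subset of ${\bf C}$ and $L$ large. For $u,u'\in\mathcal D$,

$$(s-t)\langle u',u\rangle=\langle u',(\Pi+s)u\rangle-\langle(\Pi+t)u',u\rangle.$$

Set $M=R_t^*R_s$, and take $u=R_s\chi$, $u'=R_t\chi'$. With (6) and (7) we get

$$L|\langle\chi',M\chi\rangle|\le\|R_t\chi'\|\,\|\chi\|+\|\chi'\|\,\|R_s\chi\|.\tag{16}$$

In particular $\|M\|\le C/L$.

On zero modes the bound improves. Let $f\in\mathcal Z_t$, and let $\zeta$ be a smooth cutoff equal to 0 for $\varrho<1/L$ and to 1 for $\varrho>2/L$, with $|\nabla\zeta|\le CL$. By (10),

$$\|(1-\zeta)f\|\le CL^{\alpha-1}\|f\|,\qquad\|D_t\zeta f\|\le CL^\alpha\|f\|.$$

The difference $D_s-D_t$ is a scalar of modulus $L$, and $R_s(D_s-D_t)\zeta f=\zeta f-R_sD_t\zeta f$. Hence $\|R_sP_t\|\le CL^{\alpha-1}$. The same holds with $s$ and $t$ exchanged, so (16) gives $\|P_sMP_t\|\le CL^{\alpha-2}$.

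Suppose now that $H(k)u=Eu$, and put $\chi=D_su$ and $f=P_t\chi$. Applying $R_t^*$ to $D_t^*\chi=ER_s\chi$ gives $\chi=f+EM\chi$. For large $L$ this means $\chi=(1-EM)^{-1}f$, so the map $u\mapsto f$ is injective. Moreover $P_s\chi=0$, and therefore

$$\|P_sf\|\le\big(|E|\,\|P_sMP_t\|+CL^{-2}\big)\|f\|\le CL^{\alpha-2}\|f\|.\tag{17}$$

For large $L$, (17) is incompatible with (14). So $\dim\ker(H(k)-E)\le1$ once $|\operatorname{Im}k|$ is large, uniformly for bounded $E$. At $E=0$ we have $\chi=f$ and $P_sf=0$, so the same conclusion holds for *all* $k\in{\bf C}^2$.

To finish the proof of (II), consider

$$\mathcal S=\{(k,E)\in({\bf C}^2/2\pi{\bf Z}^2)\times{\bf C}:\ \dim\ker(H(k)-E)\ge2\}.$$

The operators $H(k)-E:\mathcal D\to\mathcal D^*$ form a holomorphic Fredholm family of index zero. Locally, a Schur complement reduces them to finite matrices, and $\mathcal S$ is given by the vanishing of minors. It is thus a closed analytic set.

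We have just shown that the projection of $\mathcal S$ to the $E$-plane is proper and omits $E=0$. By Remmert's theorem [16], the image of an analytic set under a proper holomorphic map is analytic. An analytic subset of ${\bf C}$ that omits a point has no finite accumulation point. This proves (II).

There is a by-product. For $b\in{\bf Z}^2$ large, (14) and (17) show that $H(k)-E$ is invertible. The $k$ at which it is not invertible therefore form a proper analytic subset of ${\bf C}^2$, and $F_E$ has measure zero. As in [13], it follows that $H_{p/q}$ has no eigenvalues.

We can now describe the Fermi curves. Let $\mathcal E$ consist of the real energies at which bands touch, together with the critical values of the bands where they are simple. A simple band is real analytic, and a real analytic function takes finitely many critical values on each compact subset of its domain [17]. By (II), $\mathcal E$ is closed and countable.

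For $E\notin\mathcal E$, the set $F_E$ is a finite union of disjoint smooth circles in $\mathbb T$. Each circle is contractible. Indeed, a circle of homology class $(m,l)\neq0$ has intersection number $\pm(m^2+l^2)$ with its image under the quarter turn. That image is also a component of $F_E$, so the two circles are equal or disjoint, which is a contradiction. The coordinates $k_1,k_2$ therefore have single-valued branches near $F_E$. Cutting these off, we obtain $\theta_1,\theta_2\in C^\infty(\mathbb T)$ with

$$\nabla\theta_1=(1,0),\qquad\nabla\theta_2=(0,1)\qquad\text{near }F_E.\tag{18}$$

We will now change the flux slightly. The idea that closed orbits become narrow levels, and the role of the fourfold symmetry, come from the semiclassical theory of Harper's equation [1,5,18]. The conditions (2) allow a direct proof for our singular operator.

Keep $\alpha_0=p/q$, with its torus $\mathbb T$ and its Fermi curves. Let $U,V$ obey (3) with flux $\alpha$, and put $h=2\pi q(\alpha-\alpha_0)$. By (3), the unitaries

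$$Y_{ml}=e^{ih(my-lx)}U^{qm}V^{ql}$$

preserve (2), and $Y_{ml}Y_{m'l'}=e^{ihqlm'}Y_{m+m',l+l'}$. For a smooth function $\varphi=\sum\varphi_{ml}e^{iq(mk_1+lk_2)}$ on $\mathbb T$, define

$$\operatorname{Op}(\varphi)=\sum\varphi_{ml}Y_{ml}.$$

This is a smooth operator-valued function of $r$, bounded uniformly in $h$. Both it and its adjoint preserve $\mathcal D$. Its gradient in $r$ is

$$\nabla\operatorname{Op}(\varphi)=\frac hq\big(-\operatorname{Op}(\partial_2\varphi),\ \operatorname{Op}(\partial_1\varphi)\big).\tag{19}$$

If $\tilde\varphi=1$ near the support of $\varphi$, then for every $N$,

$$\operatorname{Op}(\tilde\varphi)\operatorname{Op}(\varphi)=\operatorname{Op}(\varphi)+O(|h|^N).\tag{20}$$

To see this, expand $e^{ihqlm'}$ by Taylor's formula. The term of order $j\ge1$ is a multiple of $\operatorname{Op}(\partial_2^j\tilde\varphi\,\partial_1^j\varphi)=0$. The rapid decay of the Fourier coefficients controls the remainder.

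We also need a compactness statement, which holds at any rational $\alpha_0$. Write $\mathfrak a_E(\Phi,\Psi)=\langle\nabla\Phi,\nabla\Psi\rangle-E\langle\Phi,\Psi\rangle$, with scalar products in $L^2(Q;\mathcal K)$.

**(III)** *Let $U_n,V_n$ obey (3) with fluxes $\alpha_n\to\alpha_0$, and let $E_n\to E$. Let $\Psi_n$ be unit vectors in the corresponding domains $\mathcal D_n$, with $|\mathfrak a_{E_n}(\Phi,\Psi_n)|\le\varepsilon_n\|\Phi\|_{H^1}$ for all $\Phi\in\mathcal D_n$ and $\varepsilon_n\to0$. Then $E\in\Sigma_{\alpha_0}$, and $\|\operatorname{Op}(\varphi)\Psi_n\|\to0$ for every smooth $\varphi$ that vanishes on $F_E$.*

Taking $\Phi=\Psi_n$ shows that the $\Psi_n$ are bounded in $H^1$. Fix a free ultrafilter. Let $\mathcal K$ be the Hilbert space of bounded sequences $(a_n)$, $a_n\in\mathcal K_n$, with scalar product $\lim\langle a_n',a_n\rangle$ along the ultrafilter and with null vectors removed. The sequences $U_n,V_n$ induce unitaries $U,V$ on $\mathcal K$ with flux $\alpha_0$.

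Expand $\Psi_n=\sum_i c_i(r)a_{n,i}$ in the Neumann eigenfunctions of $Q$. Put $\Psi=\sum_ic_i(r)a_i$, where $a_i=(a_{n,i})_n$. By Fatou's lemma $\Psi\in H^1$. The $H^1$ bound makes the tails of the series uniformly small in $L^2(Q)$ and in $L^2(\partial Q)$. So $\Psi$ has norm 1 and satisfies (2).

Each test function (4) for $U,V$ is represented by a sequence of test functions (4) for $U_n,V_n$, with the same scalar $f$ or $g$. In the $H^1$ pairing with this fixed scalar function, the tails are again uniformly small. Hence $\mathfrak a_E(\Phi,\Psi)=0$ on the core, and $\Psi$ is an eigenvector of $H(U,V)$ with energy $E$.

By (5), the spectral measure of $K$ in the state $\Psi$ is carried by $F_E$. So $F_E$ is not empty, and $\lim\|\operatorname{Op}(\varphi)\Psi_n\|=\|\varphi(K)\Psi\|=0$. The ultrafilter was arbitrary, and this proves (III).

We use (III) to show that eigenstates at flux near $\alpha_0$ carry almost no current. Let $J$ be a compact set disjoint from $\mathcal E$. We claim that for every $N$ and all small $h\ne0$, every normalized eigenvector $\Psi$ of $H(U,V)$ with energy in $J$ satisfies

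$$|\operatorname{Im}\langle\Psi,\nabla\Psi\rangle|\le C_N|h|^N.\tag{21}$$

It is enough to prove this along each sequence of eigenvectors with $h\to0$ and energies $E'\to E\in J$. Let $O=\operatorname{Op}(\varphi)$. For $\Phi\in\mathcal D$, the eigenvalue equation gives $\mathfrak a_{E'}(O^*\Phi,\Psi)=0$, and therefore

$$\mathfrak a_{E'}(\Phi,O\Psi)=\langle\nabla\Phi,(\nabla O)\Psi\rangle-\langle\Phi,(\nabla O)\cdot\nabla\Psi\rangle.\tag{22}$$

Let $\mathcal C$ be the class of smooth functions that vanish near $F_E$. We show by induction on $N$ that

$$\|\operatorname{Op}(\varphi)\Psi\|+\|\operatorname{Op}(\varphi)\nabla\Psi\|\le C_{N,\varphi}|h|^N\qquad\text{for all }\varphi\in\mathcal C.\tag{23}$$

The case $N=0$ is clear. If (23) holds for $N$, then by (19) the right side of (22) is at most $C|h|^{N+1}\|\Phi\|_{H^1}$.

Suppose that $\|O\Psi\|/|h|^{N+1}\to\infty$ along a subsequence. Then the unit vectors $\tilde\Psi=O\Psi/\|O\Psi\|$ satisfy the hypothesis of (III). Choose $\tilde\varphi\in\mathcal C$ equal to 1 near the support of $\varphi$. By (III), $\operatorname{Op}(\tilde\varphi)\tilde\Psi\to0$, while by (20), $\operatorname{Op}(\tilde\varphi)\tilde\Psi-\tilde\Psi\to0$. This is impossible, so $\|O\Psi\|\le C|h|^{N+1}$. Taking $\Phi=O\Psi$ in (22) gives the same bound for $\nabla(O\Psi)$, and hence for $O\nabla\Psi$. This completes the induction.

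Now take $\Phi=\Psi$ and $\varphi=\theta_1$ in (22). The left side vanishes, because $\Psi$ is an eigenvector. By (18) and (19), $(q/h)\nabla O$ is $(0,1)$ plus operators whose symbols lie in $\mathcal C$. With (23), this gives the $y$-component of (21). The choice $\varphi=\theta_2$ gives the $x$-component.

We can now prove (I). Fix $\Lambda,\gamma,\varepsilon>0$. Call a flux $\alpha$ *good* if $\Sigma_\alpha\cap[0,\Lambda]$ is covered by open intervals $I$ with $\sum|I|^\gamma<\varepsilon$. We show that the good fluxes contain a dense open subset of $(0,\frac12)$.

Take a rational $\alpha_0=p/q$ in this interval. Since $\mathcal E$ is countable, it is covered by open intervals with $\sum|I|^\gamma<\varepsilon/2$. Let $J_0$ be the rest of $[0,\Lambda]$, and let $J$ be a compact neighbourhood of $J_0$ disjoint from $\mathcal E$.

The flux $\alpha_n=\alpha_0+1/n$ has denominator at most $qn$. Dropping the conditions (2) lowers all eigenvalues, and leaves at most $qn$ copies of the Neumann Laplacian of $Q$. So at most $Cn$ bands of $H_{\alpha_n}$ meet $[0,\Lambda]$.

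Along any straight line in $k$, a band is piecewise analytic [19]. By the Feynman–Hellmann formula, its slope is a component of $2\operatorname{Im}\langle\Psi,\nabla\Psi\rangle$ for a normalized eigenvector $\Psi$. By (21), the slope is $O(n^{-N})$ as long as the band lies in $J$. Any two quasimomenta are joined by a segment of length at most $2\pi$. For large $n$, a band that meets $J_0$ therefore never leaves $J$, and its width is $O(n^{-N})$.

These bands add $O(n^{1-N\gamma})$ to the sum. Choosing $N>1/\gamma$, we find that $\alpha_n$ is good for large $n$. Now apply (III) at the rational flux $\alpha_n$ to approximate eigenvectors of $H_\alpha$. It shows that the same open cover contains $\Sigma_\alpha\cap[0,\Lambda]$ for all $\alpha$ close enough to $\alpha_n$. Thus the good fluxes contain a dense open set.

We intersect these sets over $\Lambda=1/\gamma=1/\varepsilon=1,2,3,\ldots$. By Baire's theorem, $\Sigma_\alpha$ has Hausdorff dimension zero on a dense $G_\delta$.

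It remains to exclude eigenvalues, for which we use a category argument of the type introduced by Simon [20]. Fix a vector $\psi$, and let $\nu_\alpha$ be its spectral measure for $H_\alpha$. As $\alpha\to\alpha_0$, the operator $V$ of the crystal converges strongly. For non-real $E$, the vectors $(H_\alpha-E)^{-1}\psi$ are bounded in $H^1(Q;\ell^2)$. Every weak limit point satisfies (2) at $\alpha_0$, and solves the resolvent equation against the core (4). So the resolvents converge weakly, and $\nu_\alpha\to\nu_{\alpha_0}$ weakly.

For rational $\alpha_0$ we saw that $\nu_{\alpha_0}$ has no atoms. The largest atom of $\nu_\alpha$ is therefore less than $\varepsilon$ on a dense open set of fluxes. Intersecting over a dense sequence of $\psi$ and over $\varepsilon=1,\frac12,\frac13,\ldots$ gives a dense $G_\delta$ on which $H_\alpha$ has no eigenvalues.

On the intersection of the two $G_\delta$ sets, $\Sigma_\alpha$ is closed and has measure zero. It has no isolated points, since an isolated point would be an eigenvalue. It is therefore a Cantor set, and it carries only singular continuous spectrum. This proves (I).

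In the $A_x=0$ gauge the flux enters only through the relation (3), and this is what let us compare different fluxes despite the singularities at the tubes. The proof needs no tight-binding limit and no adjustable potential. It does not show that the set of fluxes in (I) has positive measure, because we have no control of the constants in (21) as $q$ grows. Whether the spectrum is a Cantor set for every irrational flux is not settled here.
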